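\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb,enumerate}

\newcommand{\ri}{{\rm i}}
\newcommand{\rme}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{{\rm O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\rr}{{\rm r}}
\newcommand{\rl}{{\rm l}}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
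\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Gell-Mann and Low theorem\\ for one-dimensional metals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Many-body theory describes an interacting metal as the state obtained from the
Fermi sea by turning on the interaction slowly. Since a metal has no gap, the
usual adiabatic theorems justify this only if the switching time diverges with
the volume. We prove that, in one dimension and at weak coupling, the switching
time can be chosen independently of the volume. At fixed coupling, the switched
Fermi sea and the interacting ground state agree on every local observable up to
a power of the switching rate, uniformly in the length of the chain. The result
covers spinless fermions with any reflection invariant finite range interaction,
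at every density, and the repulsive Hubbard chain away from half filling.
Integrability is not used.
\end{abstract}

\section{Introduction}

The ground state of an interacting metal is traditionally reached from the free
Fermi sea. One evolves the latter with the Hamiltonian
$H_0+\rme^{-\eps|t|}\lambda V$ and lets $\eps$ go to zero. This prescription of
Gell-Mann and Low~\cite{GML} underlies zero temperature perturbation theory, and
the same idea underlies Landau's theory of Fermi liquids. It was justified by
Nenciu and Rasche~\cite{NR} for an isolated simple eigenvalue, and by Brouder,
Panati and Stoltz~\cite{BPS} for an isolated degenerate one. In a metal of size
$L$ the gap closes as $L\to\infty$, and these theorems require $\eps$ to be small
in terms of $L$. The adiabatic theorem without gap of Avron and Elgart~\cite{AE}
is not uniform in $L$ either. Many-body theory needs the opposite order of limits,
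in which the volume is infinite from the start.

\medskip

For insulators the problem has been solved: local observables follow the ground
state uniformly in the volume as long as a gap stays open~\cite{BDF,MT,HT,GLMP}.
For metals the answer is much less clear. Kohn and Luttinger~\cite{KL} pointed
out that the switching may lead to the wrong Fermi surface, and low dimensional
gapless systems need not have an adiabatic limit~\cite{PG}. An adiabatic theorem
for metals is described in~\cite{GLMP} as not expected, and in~\cite{PSS} as not
available. The Luttinger model, which is quadratic in bosonic variables, can be
treated explicitly~\cite{DHZ}. For interacting lattice fermions, the closest
result known to us is due to Porta, Scola and Singh~\cite{PSS}. They start from
the interacting equilibrium state of a chain, and prove linear response to an
external potential whose amplitude vanishes with the switching rate.

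We prove here the Gell-Mann and Low theorem for weakly interacting
one-dimensional metals. The perturbation is the interaction itself, its strength
is fixed, and the errors are uniform in $L$. There are two ingredients. The first
is an operator inequality of Harnack type, which takes the place of the gap: if
the imaginary time evolution is stable at complex coupling, then the time
averaged interaction is bounded by the excitation energy. It is proved by complex
interpolation~\cite{Stein}, and used in a Gronwall argument reminiscent of the
relative entropy method~\cite{Yau}. Complex parameters have recently been used in
a different way, to prove the existence of a gap~\cite{RT,BGLW}.

The second ingredient is the proof of this stability, by a renormalization group
analysis. The equilibrium theory of these chains, including its analyticity in
the coupling, is due to Benfatto, Gallavotti, Mastropietro and their
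collaborators~\cite{BGPS,BM,Mas,BFM,MP}. The estimate that we need is not stated
in these works, and we prove it in full. The vanishing of the beta function is
obtained there from a reference model. We derive it instead from a matrix of
Landau parameters which is almost conserved by the flow, and which plays the role
of Haldane's velocities $v_N$ and $v_J$~\cite{Hal}. The way in which we compare
different cutoffs is taken from the exact renormalization group, see~\cite{Son}.

\section{Statement of the results}

\subsection{Structure of the model}

Consider $n$ species of fermions $c_{x,a}$, $a=1,\dots,n$, on the ring $\Z/L\Z$,
with number operators $\hat N_a$ and free Hamiltonian
\[
H_0=\sum_{a=1}^n\sum_{p}\omega_a(p)\,\hat c^*_{p,a}\hat c_{p,a},
\qquad p\in\tfrac{2\pi}{L}\Z \ \text{ mod } 2\pi .
\]
A \emph{local observable} $O$ is a polynomial in the $c_{x,a}$ and $c^*_{x,a}$
which does not depend on $L$. Its translates are denoted by $O_x$, and $L$ is
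always assumed large enough for the ring to contain its support.

\begin{assumption}[Fermi sea]\label{ass:sea}
Each $\omega_a$ is a real even trigonometric polynomial with $\omega_a'>0$ on
$(0,\pi)$. The particle numbers $N_a=N_a(L)$ are odd, and
$N_a/L\to\bar\rho_a\in(0,1)$.
\end{assumption}

We denote by $\cH_N$ the subspace with these particle numbers, and set
$p_a=\pi N_a/L$. The ground state of $H_0$ in $\cH_N$ is the Fermi sea $\Phi$, in
which the modes $|p|<p_a$ are filled. The gap above it is of order $1/L$.

\begin{assumption}[Interaction]\label{ass:V}
The interaction is $V=\sum_xV_x$, where $V_0$ is a self-adjoint local observable
which commutes with each $\hat N_a$, and $V$ is invariant under the reflection
$x\mapsto-x$. Moreover, one of the following conditions holds.
\begin{enumerate}[(A)]
\item For all $a\neq a'$, $\bar\rho_a\neq\bar\rho_{a'}$ and
$\bar\rho_a+\bar\rho_{a'}\neq1$.
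\item The species are the two states of a spin, with $\omega_1=\omega_2$,
$N_1=N_2$ and $\bar\rho_1\neq1/2$, and
\[
V=\frac12\sum_{x,y,a,a'}U(x-y)\,c^*_{x,a}c^*_{y,a'}c_{y,a'}c_{x,a},
\]
where $U$ is real, even and finitely supported, and
$\hat U(p)=\sum_xU(x)\rme^{\ri px}$ satisfies $\hat U(2\pi\bar\rho_1)>0$.
\end{enumerate}
\end{assumption}

\begin{remark}
Condition (A) is empty for spinless fermions. It also covers the Hubbard chain
with nonzero magnetization away from half filling, for both signs of the
interaction. Condition (B) covers the repulsive Hubbard chain with zero
magnetization. Section~\ref{sec:ext} treats even particle numbers, for which the
free ground state is degenerate, and shows that the reflection invariance cannot
be dropped.
\end{remark}

We write $H(\lambda)=H_0+\lambda V$, and $E(\lambda)$ for its lowest eigenvalue
in $\cH_N$.

\subsection{Switching procedure}

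We use the same class of switching functions as~\cite{BPS}. It contains
$f(\tau)=\rme^\tau$.

\begin{assumption}\label{ass:f}
The function $f:(-\infty,0]\to[0,1]$ is ${\rm C}^2$ and non-decreasing, $f(0)=1$,
and $f$ and $f''$ are integrable.
\end{assumption}

Then $f'$ is bounded and integrable, and $f(-\infty)=0$. The switched Fermi sea
is $\Psi_\eps=\Psi_\eps(0)$, where
\begin{equation}\label{eq:schr}
\ri\frac{d}{dt}\Psi_\eps(t)=H\big(\lambda f(\eps t)\big)\Psi_\eps(t),
\qquad \lim_{t\to-\infty}\rme^{\ri tH_0}\Psi_\eps(t)=\Phi .
\end{equation}
The Gell-Mann and Low wavefunction $\Psi_\eps/\langle\Phi,\Psi_\eps\rangle$
defines the same state. We formulate the result in terms of expectation values,
which keep their meaning as $L\to\infty$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{ass:sea}, \ref{ass:V} and~\ref{ass:f} hold. Set
$\vartheta=1/4$ in case (A) and $\vartheta=1/12$ in case (B). There exist
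$\lambda_0>0$, $L_0$ and $C$ such that the following holds for
$0<\lambda\le\lambda_0$, $L\ge L_0$ and $0<\eps\le1$. The ground state $\Omega$
of $H(\lambda)$ in $\cH_N$ is non-degenerate, and
\begin{equation}\label{eq:energy}
0\le\frac1L\Big(\langle\Psi_\eps,H(\lambda)\Psi_\eps\rangle-E(\lambda)\Big)
\le C\eps^{\vartheta}.
\end{equation}
For every local observable $O$,
\begin{equation}\label{eq:local}
\big|\langle\Psi_\eps,O\Psi_\eps\rangle-\langle\Omega,O\Omega\rangle\big|
\le C_{O,\lambda}\,\eps^{\vartheta/2},
\end{equation}
where $C_{O,\lambda}$ depends neither on $L$ nor on $\eps$.
\end{theorem}

In particular, the limit $\eps\to0$ may be taken after the thermodynamic limit.
The exponents are presumably not optimal: in the Luttinger model, the excess
energy is of order $\eps^2$ up to a logarithm~\cite{DHZ}.

\medskip

The theorem is deduced from a statement on time-independent Hamiltonians with
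complex coupling. For $r>0$, let
\[
\cD=\{|z|<2r\}\ \text{ in case (A)},\qquad
\cD=\{0<|z|<2r,\ |\arg z|<3\pi/4\}\ \text{ in case (B)}.
\]
We call a local observable \emph{symmetric} if it is self-adjoint and commutes
with the $\hat N_a$, with the reflection and, in case (B), with the spin
rotations. We write $\mathbf O=\sum_xO_x$.

\begin{proposition}\label{prop:stab}
Let Assumptions~\ref{ass:sea} and~\ref{ass:V} hold. There exist $r>0$, $L_0$ and
$C$, and for each symmetric $O$ a number $\sigma_O>0$, with the following
property. For $L\ge L_0$ there is a holomorphic function $E(z,\sigma)$ on
$\cD_O=\cD\times\{|\sigma|<\sigma_O\}$, which is an eigenvalue of
$H_0+z(V+\sigma\mathbf O)$ in $\cH_N$, and such that
\begin{equation}\label{eq:stab}
\Big\|\rme^{-t\,(H_0+z(V+\sigma\mathbf O)-E(z,\sigma))}\big|_{\cH_N}\Big\|
\le\rme^{CL}\qquad\text{for all }t\ge0 .
\end{equation}
\end{proposition}

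For real $(z,\sigma)$, this forces $E(z,\sigma)$ to be the lowest eigenvalue. The
right-hand side of~\eqref{eq:stab} is large, but only its logarithm will matter.

\medskip

The proof has four steps:
\begin{enumerate}[(i)]
\item we deduce Theorem~\ref{thm:main} from Proposition~\ref{prop:stab}
(Section~\ref{sec:adiab});
\item we define a renormalization map and construct an approximate invariant of
this map (Sections~\ref{sec:RG} and~\ref{sec:inv});
\item we use the invariant to show that the effective potentials stay small at
all scales, for suitable chemical potentials (Section~\ref{sec:flow});
\item we bound the imaginary time correlations of arbitrary operators, which
gives Proposition~\ref{prop:stab} (Section~\ref{sec:stab}).
\end{enumerate}
The many-body results used without proof are the Lieb--Robinson bound, the tree
formula for fermionic truncated expectations, and the determinant bound for the
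free propagator. They are recalled where needed.

\section{Proof of the results}

\subsection{From complex couplings to the adiabatic limit}\label{sec:adiab}

\begin{lemma}\label{lem:harnack}
Let $h(\zeta)$ be a matrix valued function which is holomorphic near the strip
$|{\rm Im}\,\zeta|\le\pi/2$, bounded on it, and Hermitian for real $\zeta$.
Assume that $\|\rme^{-th(\zeta)}\|\le K$ on the strip, for all $t\ge0$. Then, at
each real point and for each $T>0$,
\[
\pm\frac1T\int_0^T\rme^{\ri sh}\,h'\,\rme^{-\ri sh}\,ds\ \le\ h+\frac{2\log K}{\pi T}.
\]
\end{lemma}

\begin{proof}
We may assume that the point is $0$. Consider
$F(\zeta)=\exp\big(-\ri T\rme^{-\zeta}h(\pm\zeta)\big)$ for
$0\le{\rm Im}\,\zeta\le\pi/2$. This matrix is unitary on the real axis. On the
upper boundary $-\ri T\rme^{-\zeta}$ is negative, so that $\|F\|\le K$. Inside,
$\log\|F\|=\OO(\rme^{|{\rm Re}\,\zeta|})$. Since the width is $\pi/2$, the
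Phragm\'en--Lindel\"of principle applies and gives $\|F(\ri y)\|\le K^{2y/\pi}$.
Denoting the time average by $\overline{h'}$, Duhamel's formula gives
\[
F(0)^*F(\ri y)=1+yT\big(\pm\overline{h'}-h\big)+\OO(y^2).
\]
Take expectations in a unit vector and let $y\downarrow0$.
\end{proof}

\paragraph{Bound on the averaged interaction.}
We work in $\cH_N$, and first use Proposition~\ref{prop:stab} with $O=0$. The
function
\[
\varphi(\zeta)=r\tanh(\zeta/2)\ \text{ in case (A)},\qquad
\varphi(\zeta)=r\,(1+\rme^{-\zeta})^{-3/2}\ \text{ in case (B)},
\]
maps the closed strip into $\cD$ and is increasing on $\R$. Let $\xi(\lambda)$ be
its inverse on the real axis, and $\lambda_0=r/2$. On $(0,\lambda_0]$, $\xi$ is
bounded in case (A), and $\xi(\lambda)=\frac23\log\lambda+\OO(1)$ in case (B).
Set $V(s)=\rme^{\ri sH(\lambda)}V\rme^{-\ri sH(\lambda)}$ and
$\overline V=T^{-1}\int_0^TV(s)\,ds$. Lemma~\ref{lem:harnack} for
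$h=(H-E)\circ\varphi$ gives
\begin{equation}\label{eq:harnack}
\pm\big(\overline V-E'(\lambda)\big)\le
\xi'(\lambda)\Big(H(\lambda)-E(\lambda)+\frac{CL}{T}\Big).
\end{equation}

Let $E_k(\lambda)$ be an analytic branch of eigenvalues. Taking the expectation
of~\eqref{eq:harnack} in its eigenvector and letting $T\to\infty$, we find
$|(E_k-E)'|\le\xi'\,(E_k-E)$. Hence $E_k-E$ vanishes either everywhere or nowhere
on $(0,\lambda_0]$. The ground state is simple near $\lambda=0$, so it is simple
on $[0,\lambda_0]$.

\paragraph{Estimate of the excess energy.}
Let $T=\eps^{-1/4}$ and $Q(\lambda)=\int_0^T(1-s/T)V(s)\,ds$. Then
\[
\ri[H(\lambda),Q]=\overline V-V,\qquad\|Q\|\le CLT,\qquad
\|\partial_\lambda Q\|\le CLT^3 .
\]
To check the last bound, we use the Lieb--Robinson estimate
$\|[V_x(s),V_y]\|\le C\rme^{C|s|-{\rm dist}(x,y)}$, valid for even local
observables and finite range dynamics~\cite{NSY}. It implies
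$\|[V,V(s)]\|\le CL(1+|s|)$, and therefore
$\|\partial_\lambda V(s)\|\le CL(1+|s|)^2$ by Duhamel's formula.

Write $\lambda_t=\lambda f(\eps t)$, denote by $\langle\cdot\rangle$ the
expectation in $\Psi_\eps(t)$, and define
\[
e(t)=\frac1L\big\langle H(\lambda_t)-E(\lambda_t)\big\rangle,\qquad
y(t)=e(t)+\frac{\dot\lambda_t}{L}\big\langle Q(\lambda_t)\big\rangle+C_1\eps^{1/4}.
\]
The middle term is $\OO(\eps T)$, so that $y\ge e+C/T$ if $C_1$ is large enough.
Since $\dot e=L^{-1}\dot\lambda_t\langle V-E'\rangle$ and $\dot\lambda_t\ge0$,
inequality~\eqref{eq:harnack} gives
\[
\dot y=\frac1L\Big\langle\dot\lambda_t(\overline V-E')+\ddot\lambda_tQ
+\dot\lambda_t^2\,\partial_\lambda Q\Big\rangle
\le y\,\frac{d}{dt}\xi(\lambda_t)+C\big(|\ddot\lambda_t|T+\dot\lambda_t^2T^3\big).
\]
The time integral of the last term is $\OO(\eps T^3)=\OO(\eps^{1/4})$. Besides,
$|\dot e|\le C\dot\lambda_t$, so that $e\le e(-\infty)+C\lambda_*$ at a time when
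$\lambda_t=\lambda_*$. Gronwall's lemma, started from this time, gives
\begin{equation}\label{eq:gronwall}
e(0)\le C\rme^{\xi(\lambda)-\xi(\lambda_*)}
\big(e(-\infty)+\lambda_*+\eps^{1/4}\big),\qquad0<\lambda_*\le\lambda .
\end{equation}
Here $e(-\infty)=0$, and the choice $\lambda_*=\min(\lambda,\eps^{1/4})$
proves~\eqref{eq:energy}.

\paragraph{Local observables.}
The vectors $\Phi$, $\Psi_\eps$ and $\Omega$ are eigenvectors of the
translations, of the reflection and of the $\hat N_a$. In case (B) they are spin
singlets; for $\Omega$ this follows by continuity in $\lambda$. Averaging $O$ and
taking its real and imaginary parts, we may thus assume that it is symmetric. Let
$\Psi\in\cH_N$ be a unit vector with excess energy $Le$. Since
$|E(\lambda,\sigma)|\le CL$ for complex $\sigma$, the variational principle and
Cauchy's estimate give
\[
Le+\lambda\sigma\langle\Psi,\mathbf O\Psi\rangle\ge E(\lambda,\sigma)-E(\lambda,0)
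\ge\sigma\,\partial_\sigma E(\lambda,0)-C_OL\sigma^2
\]
for small real $\sigma$. Taking for $\sigma$ a small multiple of $\pm\sqrt e$, we
obtain
\begin{equation}\label{eq:obs}
\big|\lambda\langle\Psi,\mathbf O\Psi\rangle-\partial_\sigma E(\lambda,0)\big|
\le C_OL\sqrt e .
\end{equation}
We apply this to $\Psi_\eps$ and to $\Omega$, and use translation invariance.
This proves~\eqref{eq:local}. It remains to prove Proposition~\ref{prop:stab}.

\subsection{The renormalization map}\label{sec:RG}

We fix an inverse temperature $\beta\ge L$. A large number $\gamma$ and then a
small number $\eta$ will be chosen. The constants $C$ and $c$, and those implied
by $\OO(\cdot)$, are independent of $L$, $\beta$, $\eta$ and of the scale. The
constants $C_0$ are also independent of $\gamma$.

\paragraph{Fields near the Fermi points.}
The $2n$ Fermi points are labelled by $\alpha=(a,\rr)$ or $(a,\rl)$, with
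$p_\alpha=p_a$ or $-p_a$, and $\bar\alpha$ is the point opposite to $\alpha$. Set
$\mu_a=\omega_a(p_a)$, $v_\alpha=\omega_a'(p_\alpha)$ and
\[
D_\alpha(k)=-\ri k_0+\omega_a(p_\alpha+k_1)-\mu_a,\qquad
k\in\mathbb K=\tfrac{2\pi}{\beta}(\Z+\tfrac12)\times\tfrac{2\pi}{L}(\Z+\tfrac12).
\]
Since $N_a$ is odd, $p_\alpha+k_1$ is an allowed momentum. Let
$\Lambda_j=\Lambda_0\gamma^{-j}$, and let $J$ be the last index with
$L\Lambda_J\ge2$. Let $\chi_j(k)=\chi(|k|/\Lambda_j)$, where $\chi$ is smooth,
has values in $[0,1]$, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$.

For $\ell=2,3$, let $\mathfrak G_j^\ell$ be the finite dimensional Grassmann
algebra with generators $\hat\psi^\pm_{\alpha,k}$, $|k|\le(\ell+1)\Lambda_j$. One
restricts to a smaller algebra by setting generators to zero. We write
\[
\psi_\alpha^\pm(x)=\frac1{\sqrt{\beta L}}\sum_k\rme^{\pm\ri k\cdot x}\hat\psi^\pm_{\alpha,k},
\qquad\rho_\alpha=\psi^+_\alpha\psi^-_\alpha,\qquad
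(\psi^+,\sa\psi^-)=\sum_{\alpha,k}\sa_\alpha(k)\hat\psi^+_{\alpha,k}\hat\psi^-_{\alpha,k},
\]
and $\int dx$ runs over $(\R/\beta\Z)\times(\Z/L\Z)$. The Gaussian convolution
with $\langle\hat\psi^-_{\alpha,k}\hat\psi^+_{\alpha,k}\rangle=G_\alpha(k)$ is
denoted by $P_G*$, and the kernel of $G$ by $\check G(x)$.

A \emph{potential} is an element of $\mathfrak G_j^\ell$ without constant term,
whose monomials conserve the number of particles of each species, the frequency,
and the momentum $p_\alpha+k_1$ modulo $2\pi$. Potentials form a space
$\mathfrak B_j^\ell$. A potential is \emph{neutral} if it conserves the number of
particles at each Fermi point. The projection $\cP$ on neutral potentials is the
average over the corresponding group $U(1)^{2n}$.

We fix $\Lambda_0$ so small that, for $L\ge L_0$, the discs of radius
$6\Lambda_0$ around $\pm p_a$ are disjoint modulo $2\pi$, and
$|D_\alpha(k)|\ge|k|/C_0$ for $|k|\le6\Lambda_0$. By Assumption~\ref{ass:V} and
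momentum conservation, we can also arrange that the only non-neutral monomials of
degree at most four in a potential have the labels of
\begin{equation}\label{eq:exceptions}
\psi^+_\alpha\psi^+_\alpha\psi^-_{\bar\alpha}\psi^-_{\bar\alpha},
\qquad\text{or, in case (B),}\qquad S^+_\rr S^-_\rl,\quad S^-_\rr S^+_\rl .
\end{equation}
Here the two species of case (B) are written $\up,\dn$, and on each side
$S^+=\psi^+_\up\psi^-_\dn$, $S^-=\psi^+_\dn\psi^-_\up$,
$S^z=(\rho_\up-\rho_\dn)/2$.

\paragraph{Norms.}
Let $\cV=\sum_m\int W_m(\xi_1,\dots,\xi_m)\psi(\xi_1)\cdots\psi(\xi_m)$, where
$m\ge2$ is even and $\xi=(x,\alpha,\pm)$. The kernels may contain delta
functions. Set
\[
N_{h,\Lambda,\ell}(W)=\sum_mh^m\max_i\sup_{\xi_i}\int|W_m|\,
\big(1+\Lambda\,{\rm diam}\{x_1,\dots,x_m\}\big)^\ell\prod_{l\neq i}d\xi_l .
\]
A covariance has determinant bound $\kappa$ if
$|\det(\langle e_i,e_l'\rangle\check G(\xi_i,\xi_l'))_{i,l\le m}|\le\kappa^{2m}$
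for all $m$, all points and all vectors $e_i,e'_l$ of norm at most one. By Gram's
inequality one may take $\kappa^2=\max_\alpha(\beta L)^{-1}\sum_k|G_\alpha(k)|$.
The next lemma is standard~\cite{SW,PS}.

\begin{lemma}\label{lem:tree}
Let $G$ have determinant bound $\kappa$, and let
$\|G\|_1=\max_\alpha\int|\check G_\alpha(x)|(1+\Lambda|x|)^\ell dx$, with
$\ell\ge0$. The term of order $p$ in $\cV$ of $-\log P_G*\rme^{-\cV}$ has kernels
$W^{(p)}$ with
\[
N_{h,\Lambda,\ell}(W^{(p)})\le\big(\|G\|_1/\kappa^2\big)^{p-1}N_{h+3\kappa,\Lambda,\ell}(W)^p .
\]
Its constant term is at most $C\beta L$ times the right-hand side.
\end{lemma}

\begin{proof}
For $p=1$ this is the determinant bound. For $p\ge2$ we use the
Brydges--Battle--Federbush formula~\cite[Appendix~D]{GMR}. It expresses the
truncated expectation of $p$ monomials as a sum over the sets of $p-1$
contractions which connect them into a tree. Each term is the product of these
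$p-1$ covariances and of an average of determinants of the above type. If the
$i$-th monomial has degree $m_i$ and carries $d_i$ tree lines, there are at most
$(p-2)!\prod_id_i\binom{m_i}{d_i}$ such sets. Each field outside the tree
contributes $h+\kappa$. The weight is submultiplicative, so that integration
along the tree gives $\|G\|_1^{p-1}$. Finally, $\sum_id_i=2(p-1)$ and
$\sum_dd\binom md\kappa^d(h+\kappa)^{m-d}\le(h+3\kappa)^m$.
\end{proof}

Fix $\varkappa$, independent of $\gamma$, such that
$(\beta L)^{-1}\sum_{|k|\le3\Lambda_j}4/|D_\alpha(k)|\le\varkappa^2\Lambda_j$ for
$j\le J$. We equip $\mathfrak B_j^\ell$ with the norm
\[
\|\cV\|=\Lambda_j^{-2}\inf_WN_{h,\Lambda_j,\ell}(W),\qquad
h=6^{\ell-1}\varkappa\Lambda_j^{1/2},
\]
where the infimum is over all kernels representing $\cV$. A smooth symbol on
$|k|\le5\Lambda_j$ is measured by
$[\sa]_j=\max_{|i|\le6}\sup\Lambda_j^{|i|}|\partial^i\sa|$. After multiplication
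by a smooth cutoff equal to one on $|k|\le4\Lambda_j$, its kernel has weighted
${\rm L}^1$ norm at most $C_0[\sa]_j$, by Poisson summation.

\paragraph{Change of cutoff.}
For a symbol $D$ and a cutoff $\chi$, define
\[
(\cT_{D,\chi}F)(\phi)=\rme^{(\phi^+,D^{-1}\phi^-)}\,(P_{\chi/D}*F)(D^{-1}\phi).
\]
This is a linear bijection of the Grassmann algebra, and its value at $\phi=0$ is
the Gaussian integral of $F$. It commutes with any restriction which keeps the
modes in the support of $\chi$.

\begin{lemma}\label{lem:change}
Let $(D,\chi)$, $(D',\chi')$ and numbers $s=(s_\alpha)$ be given, such that $D$,
$D'$ and $\Delta=(1-\chi')D+s^2\chi'D'$ do not vanish on the modes of the
algebra. Set
\[
\sa=\frac{D'(D-s^2D')}{\Delta},\qquad\sfb=\frac{sD'}{\Delta},\qquad
G=\frac{1-\chi'}{\Delta}-\frac{1-\chi}{D},
\]
and $F'(\psi)=\rme^{-(\psi^+,\sa\psi^-)}(P_G*F)(\sfb\psi)$. Then
\[
(\cT_{D',\chi'}F')(\phi)=\Big(\prod_{\alpha,k}\frac D\Delta\Big)\,(\cT_{D,\chi}F)(s\phi).
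\]
\end{lemma}

\begin{proof}
It suffices to consider one mode and $F=\rme^{\theta^+\psi^-+\psi^+\theta^-}$,
with Grassmann parameters $\theta^\pm$. For a covariance $\Gamma$,
\[
P_\Gamma*\big(\rme^{-\sa\psi^+\psi^-}F\big)=(1+\sa\Gamma)
\exp\frac{-\sa\psi^+\psi^-+\theta^+\psi^-+\psi^+\theta^-+\Gamma\theta^+\theta^-}{1+\sa\Gamma}.
\]
For $\Gamma=\chi'/D'$ one has $1+\sa\Gamma=D/\Delta$, and both sides of the claim
are found to equal
\[
\frac D\Delta\exp\frac{s^2\phi^+\phi^-+s\,\theta^+\phi^-+s\,\phi^+\theta^-+\chi\,\theta^+\theta^-}{D}.
\qedhere
\]
\end{proof}

\paragraph{Definition of the map.}
For $j<J$ and small $w\in\C^{2n}$, we apply Lemma~\ref{lem:change} with $D'=D$,
$\chi=\chi_j$, $\chi'=\chi_{j+1}$ and $s=\sqrt{1+w}$. This gives
\[
\sa=\frac{-wD}{1+w\chi_{j+1}},\qquad\sfb=\frac{\sqrt{1+w}}{1+w\chi_{j+1}},\qquad
G=\frac1D\Big(\frac{1-\chi_{j+1}}{1+w\chi_{j+1}}-1+\chi_j\Big).
\]
For $\cV\in\mathfrak B_j^\ell$ we define $R_j(\cV,w)\in\mathfrak B_{j+1}^\ell$ as
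the restriction of
\begin{equation}\label{eq:R}
(\psi^+,\sa\psi^-)-\log\big(P_G*\rme^{-\cV}\big)(\sfb\psi),
\end{equation}
with the constant term removed. The definitions for $\ell=2$ and $\ell=3$ are
compatible. With $\cT_j=\cT_{D,\chi_j}$, we have in $\mathfrak G^\ell_{j+1}$
\begin{equation}\label{eq:TR}
\big(\cT_{j+1}\rme^{-R_j(\cV,w)}\big)(\phi)={\rm const}\cdot\big(\cT_j\rme^{-\cV}\big)(s\phi).
\end{equation}

The covariance $G$ is supported in $\Lambda_{j+1}\le|k|\le2\Lambda_j$. It has
determinant bound $\varkappa\Lambda_j^{1/2}$, and $[G]_j\le C/\Lambda_j$. For
small $\cV$, Lemma~\ref{lem:tree} bounds the logarithm at scale $j$, with $h$
replaced by $h/2$. The substitution $\psi\mapsto\sfb\psi$ costs at most a factor
$2$ per field, while $h$ decreases by $\sqrt\gamma\ge4$. Hence
\begin{equation}\label{eq:holo}
R_j\text{ is holomorphic and bounded by }C\text{ for }\|\cV\|+|w|\le c .
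\end{equation}
This argument uses neither the conservation laws nor the weight, so
that~\eqref{eq:holo} also holds for arbitrary even elements and unweighted norms.
By Cauchy's estimates,
\begin{equation}\label{eq:lin}
\begin{aligned}
R_j(\cV,w)&=A_j\cV-(\psi^+,wD\psi^-)+\OO\big((\|\cV\|+|w|)^2\big),\\
\partial_\cV R_j(\cV,w)&=A_j+\OO(\|\cV\|+|w|),
\end{aligned}
\end{equation}
where $A_j\cV=P_{G_j}*\cV$ and $G_j=(\chi_j-\chi_{j+1})/D$.

\paragraph{Power counting.}
A potential is \emph{local} if it is a linear combination of
\[
\sm_\alpha=\Lambda_j(\psi^+_\alpha,\psi^-_\alpha),\qquad
(\psi^+_\alpha,-\ri k_0\psi^-_\alpha),\qquad
(\psi^+_\alpha,v_\alpha k_1\psi^-_\alpha),\qquad
\int\rho_\alpha\rho_{\alpha'}\quad(\alpha\neq\alpha'),
\]
and, in case (B), of $\int S_\rr^\pm S_\rl^\mp$. The coefficients of the first
four families are denoted by $\nu_\alpha$, $w_\alpha$, $u_\alpha$ and
$g_{\alpha\alpha'}=g_{\alpha'\alpha}$, each unordered pair being counted once.

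We define a projection $\cL$ on local potentials. For the quadratic part, we
interpolate the symbol at the four points $(\pm\pi/\beta,\pm\pi/L)$ by a
combination of $1,k_0,k_1,k_0k_1$, and drop the last term. The quartic part of
$\cL\cV$ is the local one which agrees with that of $\cV$ on the generators with
momentum $k_*=(\pi/\beta,\pi/L)$. Difference quotients of a symbol are bounded by
the first moments of its kernel, so that $\|\cL\|\le C_0$. We write $\nu(\cV)$,
$w(\cV),\dots$ for the coefficients of $\cL\cV$, and
$\sm\nu=\sum_\alpha\sm_\alpha\nu_\alpha$.

\begin{lemma}\label{lem:power}
The map $A_j$ sends local potentials to local potentials. It preserves their
coefficients, except that $\nu$ becomes $\gamma\nu+\OO(\Lambda_j|g|)$. Moreover,
for $\ell=2,3$,
\[
\|(1-\cL)A_j\cV\|\le C_0\gamma^{-1}\|(1-\cL)\cV\|,\qquad
\|(1-\sm\nu)A_j\cV\|\le C_0\|\cV\| .
\]
\end{lemma}

\begin{proof}
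The only possible contraction in a local quartic term replaces $\rho_\alpha$ by
$-\check G_{j,\alpha}(0)$. This number is $\OO(\Lambda_j^2)$, because $1/D_\alpha$
is the sum of an odd and a bounded function. This proves the first claims.

By Lemma~\ref{lem:tree}, $P_{G_j}*\cV$ is bounded by $\|\cV\|$ at scale $j$, with
$h/2$ in place of $h$. Its coefficients other than $\nu$ do not depend on the
scale, and are thus bounded by $C_0\|\cV\|$. Since $(1-\cL)A_j\cL=0$, both
inequalities follow if we show that $A_j\cV$ is within $C_0\gamma^{-1}\|\cV\|$ of
some local potential. In passing to scale $j+1$, the contribution of degree $m$
is multiplied by at most $\gamma^2(4/\gamma)^{m/2}$, which settles the degrees
$m\ge6$.

For $m=2,4$, we average the kernels over translations, and discard those whose
labels are neither neutral nor in~\eqref{eq:exceptions}. In
$\mathfrak G^\ell_{j+1}$, each field equals its convolution with
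$\Lambda_{j+1}^2\phi_0(\Lambda_{j+1}x)$, for a fixed Schwartz function $\phi_0$.
For $|y|\le d$, the Taylor remainder of order $i=1,2$ of $\psi(x+y)$ at $x$ is
therefore a smeared field, whose contribution to the weighted integral at scale
$j+1$ is at most
\[
C_0\min(1,\Lambda_{j+1}d)^i\,(1+\Lambda_{j+1}d)^\ell\le C_0\gamma^{-i}(1+\Lambda_jd)^\ell .
\]
We take for $d$ the diameter of the monomial. For $m=4$ we move the fields to the
same point one by one, with $i=1$. For $m=2$ we expand to first order, with
$i=2$. In both cases the remainder has the required bound. What is left is local,
since the first monomial in~\eqref{eq:exceptions} vanishes at coinciding points.
\end{proof}

We now fix $\gamma\ge16C_0^2$, where $C_0\ge1$ is large enough for all the
estimates below.

\subsection{An approximate invariant}\label{sec:inv}

The coefficients $u$ and $g$ are marginal, and~\eqref{eq:lin} does not prevent
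them from growing. We control them by shifting the momentum of the field at one
Fermi point. This can be done in the time direction or in the space direction.
Both shifts generate tangent vectors which are multiplied by $\gamma$ at each
step. There are only $2n$ directions which expand at this rate, so that the
matrix relating the two families of vectors is almost constant. The curvature of
the bands and the finite size produce errors of order
\[
\delta_j=\Lambda_j+(L\Lambda_j)^{-1}.
\]

\begin{lemma}\label{lem:inv}
For $\delta_j\le c$ there are uniformly bounded holomorphic functions $I_j(\cU)$
and $Y_j(\cU)$ of the neutral potential $\cU\in\mathfrak B_j^3$, $\|\cU\|\le c$,
with the following properties. Here $I_j$ is a $2n\times2n$ matrix, and
$Y_j=(Y_{j,\alpha})$ is a row of $2n$ elements of $\mathfrak B_j^2$.
\begin{enumerate}[(i)]
\item Up to errors
$\OO\big(\delta_j+\|\cU\|^2+|\nu(\cU)|+|w(\cU)|+\|(1-\cL)\cU\|\big)$,
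\[
Y_j=0,\qquad(I_j)_{\alpha\alpha}=1+u_\alpha,\qquad
(I_j)_{\alpha'\alpha}=\frac{g_{\alpha\alpha'}}{2\pi|v_\alpha|}\quad(\alpha'\neq\alpha).
\]
\item If $\|\cU\|+|w|+\delta_j+\delta_{j+1}$ is small enough and
$\cU'=R_j(\cU,w)$, then
\[
I_{j+1}(\cU')-I_j(\cU)=\mathsf PY_j(\cU)+\OO(\delta_j),\qquad
Y_{j+1}(\cU')=\mathsf KY_j(\cU)+\OO(\delta_j).
\]
The linear maps $\mathsf P$ and $\mathsf K$ act on each $Y_{j,\alpha}$
separately, with $\|\mathsf P\|\le C$ and $\|\mathsf K\|\le1/2$. These maps and
the remainders are holomorphic in $\cU$.
\item In case (B), let $\iota$ exchange the labels $\rl\up$ and $\rl\dn$. If $w$
does not depend on the spin, all these objects are covariant under $\iota$.
\end{enumerate}
\end{lemma}

The rest of this section proves the lemma.

\paragraph{The shift.}
Fix $\alpha$, and let $q=(2\pi/\beta,0)$ or $q=(0,2\pi/L)$. Let $\tau$ be the
substitution $\hat\psi^\pm_{\alpha,k}\mapsto\hat\psi^\pm_{\alpha,k-q}$, the other
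fields being unchanged. It multiplies a neutral kernel of degree $m$ by a phase
which differs from $1$ by at most $m|q|\,{\rm diam}$. Hence
$\tau\cU-\cU=\OO(\|\cU\|\,|q|/\Lambda_j)$, at the price of one power of the
weight and of a factor $2$ in $h$. This is why we use two values of $\ell$.

Let $D_q$ and $\chi_q$ be obtained from $D$ and $\chi_j$ by $k\mapsto k+q$ in the
component $\alpha$. Then $\tau\cT_j=\cT_{D_q,\chi_q}\tau$. We go back from
$(D_q,\chi_q)$ to $(D,\chi_j)$ by Lemma~\ref{lem:change} with $s=1$, that is,
with
\[
\Delta=(1-\chi_j)D_q+\chi_jD,\qquad\sa=\frac{D(D_q-D)}\Delta,\qquad
\sfb=\frac D\Delta,\qquad G=\frac{1-\chi_j}\Delta-\frac{1-\chi_q}{D_q}.
\]
Define $\Sigma_j(\cU)\in\mathfrak B_j^2$ by~\eqref{eq:R}, with these symbols and
$\cV=\tau\cU$. Then $\cT_j\rme^{-\Sigma_j(\cU)}$ is proportional to
$\tau\cT_j\rme^{-\cU}$. Now $\tau$ commutes with $\phi\mapsto s\phi$, and
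$\cT_{j+1}$ is injective. Together with~\eqref{eq:TR}, this gives the exact
identity
\begin{equation}\label{eq:commute}
R_j\big(\Sigma_j(\cU),w\big)=\Sigma_{j+1}\big(R_j(\cU,w)\big)
\qquad\text{in }\mathfrak B^2_{j+1}.
\end{equation}

For $|k|\le\Lambda_j/2$ one has $\sa=D_q-D$, $\sfb=1$ and $G=0$. Elsewhere
$|\Delta|\ge c\Lambda_j$, and $G=0$ for $|k|\ge3\Lambda_j$. Thus
$[\sa]_j/\Lambda_j$, $[\sfb-1]_j$ and $\Lambda_j[G]_j$ are $\OO(|q|/\Lambda_j)$.
If we multiply $\tau\cU-\cU$, $\sa$, $\sfb-1$ and $G$ by a complex number of
modulus at most $c\Lambda_j/|q|$, the expression~\eqref{eq:R} remains bounded, by
Lemma~\ref{lem:tree}. By Cauchy's estimate, $\Sigma_j(\cU)-\cU$ is
$\OO(|q|/\Lambda_j)$, and it equals its first order term in these four quantities
up to $\OO(|q|^2/\Lambda_j^2)$. In particular,
\[
X_\alpha(\cU)=\frac{\Lambda_j}{q\cdot\nabla D_\alpha(0)}\big(\Sigma_j(\cU)-\cU\big)
\]
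is bounded and holomorphic, and $X_\alpha=\sm_\alpha+\OO(\|\cU\|+\delta_j)$. We
denote by $X^0$ and $X^1$ the rows $(X_\alpha)$ for the shifts in time and in
space, and define
\[
I_j=(\nu X^0)^{-1}\,\nu X^1,\qquad Y_j=X^1-X^0I_j .
\]
Notice that $\nu Y_j=0$.

\paragraph{Computation at first order.}
Let a dot denote $q\cdot\nabla$. At first order in $q$, in the component $\alpha$,
\[
\sa=\dot D,\qquad\sfb-1=-\frac{(1-\chi_j)\dot D}{D},\qquad
G=\frac{\dot\chi_j}{D}+\frac{\chi_j(1-\chi_j)\dot D}{D^2}.
\]
Since $\dot D(k)/\dot D(0)=1+\OO(\Lambda_j)$ for both shifts, the terms containing
$\dot D$ cancel in $X^1-X^0$ up to $\OO(\delta_j)$. To prove (i) we may assume, by
Lipschitz continuity, that $\cU$ is local and has only coefficients $u$ and $g$.
At first order in $\cU$, two terms remain in $X_\alpha^1-X_\alpha^0$. The term
$\tau\cU-\cU$ gives $u_\alpha\sm_\alpha$. The contraction with $\dot\chi_j/D$
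replaces $\rho_\alpha$ by $\Lambda_j$ times a Riemann sum, which equals, up to
$\OO(\delta_j)$,
\[
-\int\frac{d^2k}{(2\pi)^2}\,
\frac{(v_\alpha^{-1}\partial_{k_1}-\ri\partial_{k_0})\chi_j}{v_\alpha k_1-\ri k_0}
=\frac1{2\pi|v_\alpha|}.
\]
The last equality is the Cauchy--Pompeiu formula in the variable
$v_\alpha k_1-\ri k_0$. Therefore
\[
X_\alpha^1-X_\alpha^0=u_\alpha\sm_\alpha+
\sum_{\alpha'\neq\alpha}\frac{g_{\alpha\alpha'}}{2\pi|v_\alpha|}\,\sm_{\alpha'}
+\OO(\|\cU\|^2+\delta_j),
\]
which gives (i).

\paragraph{Propagation.}
Let $A=\partial_\cV R_j(\cU,w)$, acting on $\mathfrak B_j^2$, and mark with a
tilde the quantities at scale $j+1$ evaluated at $\cU'$.
Expanding~\eqref{eq:commute} to first order in $|q|/\Lambda_j=\OO(\delta_j)$, we
get $\widetilde X^i=\gamma^{-1}AX^i+\OO(\delta_j)$ for $i=0,1$. Hence
\[
\widetilde Y+\widetilde X^0(\widetilde I-I)=\widetilde X^1-\widetilde X^0I
=\gamma^{-1}AY+\OO(\delta_j).
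\]
Applying $\nu$ and solving, we obtain (ii) with
\[
\mathsf P=\gamma^{-1}(\nu\widetilde X^0)^{-1}\nu A,\qquad
\mathsf K=\gamma^{-1}A-\widetilde X^0\mathsf P .
\]
Up to $\OO(\|\cU\|+|w|+\delta_{j+1})$, the map $\mathsf K$ equals
$\gamma^{-1}(1-\sm\nu)A_j$, whose norm is at most $C_0/\gamma$ by
Lemma~\ref{lem:power}. Finally, (iii) holds because $D_\alpha$ does not depend on
the spin in case (B). \qed

\subsection{Control of the flow}\label{sec:flow}

\paragraph{The initial potential.}
Let $\bar\nu\in\C^n$, with $\bar\nu_1=\bar\nu_2$ in case (B), and consider on the
whole Fock space
\[
\mathsf H=H_0+z(V+\sigma\mathbf O)+(\bar\nu-\mu)\cdot\hat N,\qquad
Z=\Tr\rme^{-\beta\mathsf H}.
\]
We may assume that the normal ordered forms of $V$ and $O$ have no constant term.
Let $\mathcal W$ be the Grassmann symbol of
$z(V+\sigma\mathbf O)+\bar\nu\cdot\hat N$, integrated over imaginary time. By the
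Dyson series and Wick's rule, $Z/Z_{\rm free}$ is the Gaussian integral of
$\rme^{-\mathcal W}$, understood as a series in $\mathcal W$, for the time
ordered free propagator $G_{\rm free}$. This propagator has determinant bound
$2$, uniformly in $\beta$ and $L$~\cite[Theorem~2.4]{PS}, so that the series
converges.

Write $G_{\rm free}=G_<+G_>$, where $G_<$ is the covariance of
$\sum_{\alpha=(a,\cdot)}\rme^{\pm\ri p_\alpha x_1}\psi_\alpha^\pm(x)$ under
$P_{\chi_0/D}$. Determinant bounds are subadditive, by the Laplace expansion, so
$G_>$ has a uniform one. Its symbol is smooth and square integrable, and its
derivatives are $\OO((1+|k_0|)^{-2})$. Hence $\|G_>\|_1\le C$. By
Lemma~\ref{lem:tree}, for small $\mathcal W$, the element
$-\log P_{G_>}*\rme^{-\mathcal W}$ evaluated at the above field is a constant
plus a potential $\cV_0\in\mathfrak B_0^3$, which is bounded and holomorphic in
$\mathcal W$.

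We set $2r=\eta^2$, and choose $\sigma_O$ so that $\sigma\mathbf O$ has norm at
most $\eta$ in this application of Lemma~\ref{lem:tree}. For
$(z,\sigma)\in\cD_O$ and $|\bar\nu|<\eta$,
\begin{equation}\label{eq:V0}
\cV_0=(\psi^+,\bar\nu\psi^-)+\OO(\eta^2).
\end{equation}
The flow is defined, in the spaces $\mathfrak B_j^3$, by
\[
\cV_{j+1}=R_j(\cV_j,w_j),\qquad w_j=w(\cV_j).
\]
It preserves the reflection symmetry and, in case (B), the spin symmetry. Thus
$w_j$ and $\nu_j=\nu(\cV_j)$ take equal values at $\alpha$ and $\bar\alpha$, and
do not depend on the spin in case (B). In particular, $\nu_j$ lies in the same
space as $\bar\nu$. We call $\bar\nu$ \emph{admissible} if $|\bar\nu|<\eta$ and
$\|\cV_j\|<\eta$ for all $j\le J$, and \emph{tuned} if in addition $\nu_J=0$.

\begin{lemma}\label{lem:apriori}
If $\eta$ is small enough, $(z,\sigma)\in\cD_O$ and $\bar\nu$ is tuned, then
$|\bar\nu|$ and all the $\|\cV_j\|$ are at most $C\eta^2|\log\eta|\le\eta/2$.
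\end{lemma}

\begin{lemma}\label{lem:tune}
If $\eta$ is small enough, there is exactly one tuned $\bar\nu$ for each
$(z,\sigma)\in\cD_O$. It is holomorphic in $(z,\sigma)$, and
$|\bar\nu|\le C^{J+1}|z|$.
\end{lemma}

\subsubsection{Proof of Lemma~\ref{lem:apriori}}

\paragraph{Flow equations.}
Let $r_j=\|(1-\cL)\cV_j\|$, and let $\mathbf g_j$ collect the coefficients $u$
and $g$ of $\cV_j$. By~\eqref{eq:lin} and Lemma~\ref{lem:power},
\[
r_{j+1}\le C_0\gamma^{-1}(r_j+|w_j|)+C\eta^2,\qquad|w_{j+1}|\le C_0r_j+C\eta^2 .
\]
Hence $r_j+\gamma^{-1/2}|w_j|$ is at least halved at each step, up to $C\eta^2$.
With~\eqref{eq:V0}, this gives $r_j+|w_j|\le C\eta^2$. Consequently,
\begin{equation}\label{eq:drift}
|\mathbf g_0|\le C\eta^2,\qquad|\mathbf g_{j+1}-\mathbf g_j|\le C\eta^2,
\end{equation}
and $\nu_{j+1}=\gamma\nu_j+\OO(\eta^2+\Lambda_j|\mathbf g_j|)$. Solving backwards
from $\nu_J=0$, we get
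\[
|\nu_j|\le C\big(\eta^2+\Lambda_j\max_i|\mathbf g_i|\big).
\]
In case (B), the two remaining local coefficients are linear functions of
$\mathbf g_j$, by the spin symmetry. It is therefore enough to prove that
$|\mathbf g_j|\le C\eta^2|\log\eta|$.

\paragraph{Marginal coefficients.}
The indices with $\delta_j\le\eta^2$ form an interval $[j_0,j_1]$, which we call
the window. At most $C|\log\eta|$ indices lie outside it, and for those we
use~\eqref{eq:drift}. We may thus assume that the window is not empty. Write
$\cU_j=\cP\cV_j$ and $\cB_j=\cV_j-\cU_j$. Since $R_j(\cdot,w_j)$ commutes with
$U(1)^{2n}$, the term linear in $\cB_j$ has no neutral part, and
\begin{equation}\label{eq:neutral}
\cU_{j+1}=R_j(\cU_j,w_j)+\OO(\|\cB_j\|^2).
\end{equation}
Let $I_j$ and $Y_j$ be evaluated at $\cU_j$. In the window, the errors in
Lemma~\ref{lem:inv}(i) are $\OO(\eta^2)$, and Lemma~\ref{lem:inv}(ii) gives
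\begin{equation}\label{eq:IY}
\begin{aligned}
\|Y_{j+1}\|&\le\tfrac12\|Y_j\|+C\big(\delta_j+\|\cB_j\|^2\big),\\
|I_{j+1}-I_j|&\le C\big(\|Y_j\|+\delta_j+\|\cB_j\|^2\big).
\end{aligned}
\end{equation}
The sum of the $\delta_j$ over the window is $\OO(\eta^2)$. We claim that also
\begin{equation}\label{eq:sumB}
\sum_{j=j_0}^{j_1}\|\cB_j\|^2\le C\eta^2 .
\end{equation}
Then $I_j-I_{j_0}=\OO(\eta^2)$ in the window. By Lemma~\ref{lem:inv}(i),
$\mathbf g_j-\mathbf g_{j_0}=\OO(\eta^2)$, and the lemma follows.

In case (A) all local potentials are neutral, so that
$\cL\cB_j=\cL A_j\cB_j=0$. Since $R_j(\cU_j,w_j)$ is neutral,
$\cB_{j+1}=A_j\cB_j+\OO(\eta\|\cB_j\|)$. Lemma~\ref{lem:power} gives
$\|\cB_j\|\le C2^{-j}\eta^2$, which proves~\eqref{eq:sumB}. The next three
paragraphs prove~\eqref{eq:sumB} in case (B).

\paragraph{The backscattering amplitude.}
Let $v=|v_\alpha|$, $\Pi=\frac12(1+\iota)\cP$ and
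\[
\cJ_z=-2\int S_\rr^zS_\rl^z,\qquad
\cJ_\perp=-\int\big(S_\rr^+S_\rl^-+S_\rr^-S_\rl^+\big),\qquad
\cJ=\cJ_z+\cJ_\perp .
\]
The functional $b=g_{\rr\up,\rl\dn}-g_{\rr\up,\rl\up}$ satisfies $b(\cJ)=1$ and
$b\circ\Pi=0$. A spin invariant local potential is the sum of a multiple of $\cJ$
and of a potential fixed by $\Pi$. Hence $\cF_j=(1-\Pi)\cV_j$ satisfies
$\cL\cF_j=b_j\cJ$, with $b_j=b(\cV_j)$. Since $R_j(\cdot,w_j)$ preserves the
range of $\Pi$,
\[
\cF_{j+1}=A_j\cF_j+\OO(\eta\|\cF_j\|).
\]
Moreover $\cF_0$ vanishes for $z=0$, so that $\cF_0=z\cF_*+\OO(\eta|z|)$, where
$\cF_*$ is obtained by applying $1-\Pi$ to the symbol of $V$. The contractions of
this symbol are quadratic and independent of the spin, so that $A_j\cF_*=\cF_*$.
The identity
\[
\sum_{a,a'}\psi^+_{\rr a}\psi^-_{\rl a}\psi^+_{\rl a'}\psi^-_{\rr a'}
=-\tfrac12(\rho_{\rr\up}+\rho_{\rr\dn})(\rho_{\rl\up}+\rho_{\rl\dn})
-2\vec S_\rr\cdot\vec S_\rl
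\]
shows that $b(\cF_*)=\hat U(2p_1)$, which is at least $c$ for $L\ge L_0$. With
$\varrho_j=\|(1-\cL)(\cF_j-z\cF_*)\|$, Lemma~\ref{lem:power} gives
\begin{gather*}
|b_{j+1}-b_j|\le C\varrho_j+C\eta\|\cF_j\|,\qquad
\varrho_{j+1}\le\tfrac14\varrho_j+C\eta\|\cF_j\|,\\
\|\cF_j-b_j\cJ\|\le\varrho_j+C|z|(2\sqrt\gamma)^{-j}.
\end{gather*}
By induction, $\varrho_j\le C\eta|b_j|$ and
\begin{equation}\label{eq:b}
\begin{gathered}
b_0=z\,\hat U(2p_1)\big(1+\OO(\eta)\big),\qquad b_{j+1}=b_j\big(1+\OO(\eta)\big),\\
\cF_j=b_j\big(\cJ+\OO(\eta+\gamma^{-j/2})\big).
\end{gathered}
\end{equation}
In the window $\gamma^{-j/2}=\OO(\eta)$, so that
$\cB_j=b_j(\cJ_\perp+\OO(\eta))$ and $\cU_j-\Pi\cV_j=b_j(\cJ_z+\OO(\eta))$.

\paragraph{A better coordinate.}
The recursion in~\eqref{eq:b} is too crude to be iterated over the whole window.
We replace $b$ by the corresponding part of the invariant, and set
\[
\tilde b(\cU)=2\pi v\,\big(I_{\rl\dn,\rr\up}-I_{\rl\up,\rr\up}\big)(\cU),\qquad
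Y^-(\cU)=(1-\iota)Y_{\rr\up}(\cU).
\]
Both vanish when $\iota\cU=\cU$. By Lemma~\ref{lem:inv}(i) for $\cU=\eta\cJ_z$,
their derivatives at $0$ in the direction $\cJ_z$ are $1+\OO(\eta)$ and
$\OO(\eta)$. Their values at $\cU_j$ thus satisfy $\tilde b_j=b_j(1+\OO(\eta))$
and $\|Y_j^-\|\le C\eta|b_j|$.

Take the column $\rr\up$ of the identities in Lemma~\ref{lem:inv}(ii), and
subtract its image under $\iota$. By covariance and Cauchy's estimate,
\begin{equation}\label{eq:odd}
\begin{aligned}
\|Y^-(\cU')\|&\le\tfrac12\|Y^-(\cU)\|+C\|\cU-\iota\cU\|\big(\|Y(\cU)\|+\delta_j\big),\\
|\tilde b(\cU')-\tilde b(\cU)|&\le C\|Y^-(\cU)\|+C\|\cU-\iota\cU\|\big(\|Y(\cU)\|+\delta_j\big).
\end{aligned}
\end{equation}
Let $s_j=\eta\big((2/3)^{j-j_0}+(2/3)^{j_1-j}\big)$, which is at least $\delta_j$
in the window. Since $|b_j|$ varies slowly, an induction based
on~\eqref{eq:neutral}, \eqref{eq:IY} and~\eqref{eq:odd} gives
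\begin{equation}\label{eq:Ybounds}
\|Y_j\|\le C(|b_j|^2+s_j),\qquad\|Y_j^-\|\le C|b_j|(|b_j|+s_j).
\end{equation}

\paragraph{Decay of the backscattering.}
Let $M$ be a large integer, and let $[j,j+M]$ lie in the window. Constants which
depend on $M$ carry an index $M$. Let $\cU^\flat$ be the image of $\cU_j$ under
the $M$ maps $R_i(\cdot,w_i)$, $j\le i<j+M$. This neutral trajectory stays within
$C_M|b_j|^2$ of the $\cU_i$. Summing~\eqref{eq:odd} along it, with the initial
bounds~\eqref{eq:Ybounds}, we get
\begin{equation}\label{eq:block1}
|\tilde b(\cU^\flat)-\tilde b_j|\le C|b_j|^2+C_M|b_j|(|b_j|^2+s_j).
\end{equation}
The first constant does not depend on $M$, because of the factor $1/2$
in~\eqref{eq:odd}.

On the other hand, an expansion to second order in $\cB_j$ gives
$\cU_{j+M}-\cU^\flat=b_j^2(\Theta+\OO_M(\eta))$, where
\[
\Theta=-\tfrac12\cP\langle\cJ_\perp;\cJ_\perp\rangle_G
=-\iint\big\langle S_\rr^+S_\rl^-(x)\,;\,S_\rr^-S_\rl^+(y)\big\rangle_G\,dx\,dy
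\]
is a truncated convolution with $G=(\chi_j-\chi_{j+M})/D$. We have
$A_i\cJ_\perp=\cJ_\perp$, so that $\Theta$ is built in $M$ steps of the form
$\Theta\mapsto A_i\Theta+\OO(1)$. By Lemma~\ref{lem:power},
$\|(1-\cL)\Theta\|\le C$ uniformly in $M$. Since $\Theta$ is invariant under the
exchange of all spins, $\cL\Theta-b(\Theta)\cJ_z$ is fixed by $\iota$. Therefore
\begin{equation}\label{eq:block2}
\tilde b_{j+M}-\tilde b(\cU^\flat)=b_j^2\big(b(\Theta)+\OO(1)+\OO_M(\eta)\big).
\end{equation}
One contraction turns $S^+(x)S^-(y)$ into
\[
\check G(x-y)\,\psi^+_\up(x)\psi^-_\up(y)+\check G(y-x)\,\psi^+_\dn(y)\psi^-_\dn(x),
\]
and $b(\Theta)$ comes from one contraction on each side. We find the familiar
one-loop coefficient~\cite{Sol}:
\begin{align*}
b(\Theta)&=\frac1{\beta L}\sum_kG_\rr(k)\big(G_\rl(k)-G_\rl(2k_*-k)\big)\\
&=-2\int\frac{d^2k}{(2\pi)^2}\frac{(\chi_j-\chi_{j+M})^2}{k_0^2+v^2k_1^2}+\OO_M(\eta^2)
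=-\frac{M\log\gamma}{\pi v}+\OO(1)+\OO_M(\eta^2).
\end{align*}

Let $c_*=M\log\gamma/(\pi v)$. We fix $M$ so that $c_*$ is much larger than the
constants in~\eqref{eq:block1}, \eqref{eq:block2} and $b(\Theta)$ which do not
depend on $M$, and then take $\eta$ small. The numbers $x_i=1/\tilde b_{j_0+iM}$
then satisfy
\[
x_{i+1}=(1+d_i)(x_i+c_i),\qquad|c_i-c_*|\le c_*/10,\qquad\sum_i|d_i|\le C\eta .
\]
Hence $x_i=(1+\OO(\eta))(x_0+i\,\bar c_i)$, with $|\bar c_i-c_*|\le c_*/5$.
By~\eqref{eq:b} and $j_0\le C|\log\eta|$, we have $|x_0|\ge c\eta^{-2}$ and
$|\arg x_0|\le3\pi/4+C\eta|\log\eta|$. The angle between $x_0$ and $\bar c_i$
thus stays away from $\pi$, and $|x_i|\ge c(\eta^{-2}+i)$. Since
$\|\cB_j\|\le C|b_j|$, this proves~\eqref{eq:sumB}. \qed

\subsubsection{Proof of Lemma~\ref{lem:tune}}

Fix $(z,\sigma)$, and let $\Delta_j$ be the difference between the trajectories
of two admissible values $\bar\nu$ and $\bar\nu'$. Then
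$\Delta_0=(\psi^+,(\bar\nu-\bar\nu')\psi^-)+\OO(\eta|\bar\nu-\bar\nu'|)$. Suppose
that $\|(1-\sm\nu)\Delta_j\|\le\eta^{1/2}|\nu(\Delta_j)|$, as is the case for
$j=0$. By~\eqref{eq:lin} and Lemma~\ref{lem:power},
\[
|\nu(\Delta_{j+1})|\ge(\gamma-C\eta^{1/2})|\nu(\Delta_j)|,\qquad
\|(1-\sm\nu)\Delta_{j+1}\|\le(C_0\eta^{1/2}+C\eta)|\nu(\Delta_j)|,
\]
so that the assumption propagates. It follows that
\begin{equation}\label{eq:inject}
|\nu_J-\nu_J'|\ge c\,|\bar\nu-\bar\nu'| .
\end{equation}
There is thus at most one tuned value, and the Jacobian of
$\bar\nu\mapsto\nu_J$ is invertible. By the implicit function theorem, the subset
of $\cD_O$ where a tuned value exists is open, and this value is holomorphic.
This subset is closed by Lemma~\ref{lem:apriori}. It is not empty: at $z=0$ the
value $\bar\nu=0$ is tuned, and the implicit function theorem applies there too.
Hence it is all of $\cD_O$.

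For the last claim we may assume that $C^{J+1}|z|<\eta$. Then $\bar\nu'=0$ is
admissible, with $\|\cV_j\|\le C^{j+1}|z|$, and we apply~\eqref{eq:inject}. \qed

\subsection{Proof of Proposition~\ref{prop:stab}}\label{sec:stab}

We now fix $\eta$, and take for $\bar\nu$ the tuned value.

\paragraph{The partition function.}
The cutoff $\chi_{J+2}$ vanishes on $\mathbb K$. The last covariance
$\chi_J/D=(\chi_J-\chi_{J+2})/D$ therefore obeys the same bounds as the $G_j$,
and Lemma~\ref{lem:tree} applies to the last integration. Collecting the
constants from Lemma~\ref{lem:change} and from the $J+2$ integrations, we obtain
\begin{equation}\label{eq:Z}
Z=Z_{\rm free}\ \rme^{-(e_0+\dots+e_{J+1})}
\prod_{j<J}\prod_{\alpha,k}\big(1+w_{j,\alpha}\chi_{j+1}(k)\big),
\qquad|e_j|\le C\beta L .
\end{equation}
Hence $Z=\rme^{-\beta F_\beta}$, where $F_\beta$ is holomorphic on $\cD_O$ and,
at fixed $L$, bounded uniformly in $\beta$. We set $h_\beta=\mathsf H-F_\beta$.

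\paragraph{Correlations of arbitrary operators.}
Let $A$ and $B$ be normal ordered monomials of the same parity, and $0<t<\beta$.
We add to $\mathcal W$ the term $\zeta\int_0^\beta A(\tau+t)B(\tau)\,d\tau$, where
$A(\tau)$ is the Grassmann monomial at time $\tau$. It has degree at most $4nL$,
so that its unweighted norm is at most $|\zeta|\rme^{CL}$, uniformly in $t$. We
perform the same integrations as before, with $\bar\nu$ and the $w_j$ unchanged.
By the unweighted form of~\eqref{eq:holo}, each step amplifies the perturbation
by a bounded factor, and $J\le C\log L$. Thus~\eqref{eq:Z} remains valid for
$|\zeta|\le\rme^{-CL}$, with $e_j$ holomorphic in $\zeta$. By Wick's rule and
Cauchy's estimate,
\[
\Big|\Tr\big(\rme^{-(\beta-t)h_\beta}A\,\rme^{-th_\beta}B\big)\Big|
=\frac1\beta\Big|\partial_\zeta\log Z\big|_{\zeta=0}\Big|\le\rme^{CL}.
\]
For monomials of different parities the trace vanishes. A matrix unit in the
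occupation number basis is a sum of at most $2^{nL}$ monomials with coefficients
$\pm1$. The bound therefore extends to matrix units, for which the trace is a
product of two matrix elements. This gives
\[
\|\rme^{-(\beta-t)h_\beta}\|\,\|\rme^{-th_\beta}\|\le\rme^{CL}.
\]
Since $\Tr\rme^{-\beta h_\beta}=1$, the operator $h_\beta$ has an eigenvalue with
real part at most $nL\log2/\beta$. The first factor is thus at least $2^{-nL}$,
and $\|\rme^{-th_\beta}\|\le\rme^{CL}$.

\paragraph{Zero temperature limit.}
At fixed $L$, Montel's theorem gives a sequence $\beta\to\infty$ along which
$F_\beta$ and $\bar\nu$ converge to holomorphic functions $F$ and $\bar\nu$ on
$\cD_O$. The limit operator $h=\mathsf H-F$ satisfies
\begin{equation}\label{eq:fock}
\|\rme^{-th}\|\le\rme^{CL}\quad(t\ge0),\qquad\min{\rm Re}\,{\rm spec}(h)=0 .
\end{equation}
For $z$ small, depending on $L$, Lemma~\ref{lem:tune} shows that $\mathsf H$ is a
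small perturbation of $H_0-\mu\cdot\hat N$, whose unique ground state in Fock
space is $\Phi$. For such $z$, the eigenvalue of $h$ with least real part is
simple and holomorphic, and its eigenvector lies in $\cH_N$. Being purely
imaginary, it is constant, and we absorb it in $F$. Then $\det(h|_{\cH_N})$
vanishes on an open subset of $\cD_O$, hence everywhere. The function
$E=F-(\bar\nu-\mu)\cdot N$ has all the required properties. This proves
Proposition~\ref{prop:stab}, and with it Theorem~\ref{thm:main}. \qed

\subsection{Extensions}\label{sec:ext}

\paragraph{Other initial states.}
The energy estimate did not use the form of $\Phi$. If $\Phi$ is replaced
in~\eqref{eq:schr} by any unit vector of $\cH_N$ with free excess energy
$Le_{\rm in}$, then~\eqref{eq:gronwall} gives
\begin{equation}\label{eq:general}
e(0)\le C\big(e_{\rm in}+\eps^{1/4}\big)^{4\vartheta}.
\end{equation}
By~\eqref{eq:obs}, the spatial averages of symmetric observables are then within
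$C_{O,\lambda}\sqrt{e(0)}$ of their ground state values.

\paragraph{Degenerate Fermi seas.}
Consider particle numbers $N'$ with $|N_a'-N_a|\le1$. If some $N_a'$ is even, the
last shell is open and the free ground state is degenerate, as in~\cite{BPS}.
Since~\eqref{eq:fock} holds on the whole Fock space, \eqref{eq:stab} holds in
$\cH_{N'}$ with $E$ replaced by $E_1=E-(\bar\nu-\mu)\cdot(N'-N)$. Taking adjoints,
it also holds with $E_2(z)=\frac12\big(E_1(z)+\overline{E_1(\bar z)}\big)$. On the
real axis, $E_2$ is real, it is a lower bound for the energy in $\cH_{N'}$, and
$E_2-E=\OO(1)$. The Gronwall argument, with $E_2$ in place of $E$,
gives~\eqref{eq:general} in $\cH_{N'}$ with $e_{\rm in}+1/L$ in place of
$e_{\rm in}$. Thus every vector of the degenerate subspace leads to the ground
state energy density as $L\to\infty$ and $\eps\to0$. The selection of initial
states found in~\cite{BPS}, which is needed for the convergence of the
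wavefunction, is not needed for this.

\paragraph{Infinite volume and Green functions.}
The ground state energy per site has a thermodynamic limit for real $\sigma$. By
Vitali's theorem, so does
$\langle\Omega,O\Omega\rangle=(\lambda L)^{-1}\partial_\sigma E(\lambda,0)$ for
symmetric $O$. The ground states therefore converge to a state of the infinite
chain. By~\eqref{eq:local}, any infinite volume limit of the switched Fermi seas
converges to this state as $\eps\to0$. Moreover, at fixed $t$, the operator
$\rme^{\ri tH(\lambda)}c_{x,a}\rme^{-\ri tH(\lambda)}$ is a norm limit of local
observables, uniformly in $L$~\cite{NSY}. Hence the real time Green functions
computed in $\Psi_\eps$ converge to those of $\Omega$, uniformly in $L$.

\paragraph{Necessity of the reflection invariance.}
Take $n=1$, $\omega(p)=-\cos p$ and $V=\sum_p\sin p\ \hat c_p^*\hat c_p$. All the
assumptions hold, except the reflection invariance. Since $V$ is diagonal in the
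occupation numbers, $\Psi_\eps$ is proportional to $\Phi$, whereas the ground
state of $H(\lambda)$ is a displaced Fermi sea. The excess energy per site tends
to $(\sqrt{1+\lambda^2}-1)\sin(\pi\bar\rho_1)/\pi$ for every $\eps$. This is the
mechanism of Kohn and Luttinger~\cite{KL}. Under Assumption~\ref{ass:V} it is
absent, because the symmetry and the particle numbers fix the Fermi points.

\end{document}
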